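\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Null controllability of the subelliptic heat equation on Sasakian
three-manifolds: the minimal time is a mean hitting time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the heat equation of the sub-Laplacian on a closed K-contact (equivalently,
Sasakian) three-manifold, controlled from a Borel set $\omega$ of positive measure which is a
union of Reeb orbits. The structure is only assumed smooth, and no condition is put on the
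size, shape or regularity of $\omega$.

We show that the equation is null controllable in time $T$ if and only if
$T>\max_x\mathbb E_x[\tau_\omega]$, where $\tau_\omega$ is the time at which the horizontal
Brownian motion penetrates $\omega$. For a smooth domain, this threshold is the maximum of the
torsion function of the uncontrolled region. The Agmon distances found for the planar and
spherical Grushin equations are one-dimensional instances of it.

The positive statement comes from a Carleman estimate, with optimal weight, for a polynomial in
the operator that nearly vanishes on the first Landau levels. The negative statement, which
includes the critical time, comes from CR functions built with a twisted $L^2$ estimate.
\end{abstract}

\tableofcontents

\section{Introduction}
On a closed Riemannian manifold, the heat equation can be driven to zero in any time from any
set of positive measure \cite{LR,BM}. For sub-Laplacians of step two a waiting time may appear,
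and the main problem of the subject is to identify it geometrically. We solve this problem for
an infinite-dimensional family of contact structures, and for all control sets that respect
their symmetry. We first review what is known.

\subsection{The Grushin and Heisenberg equations}
Beauchard, Cannarsa and Guglielmi \cite{BCG} discovered that the equation
$(\partial_t-\partial_x^2-x^2\partial_y^2)f=u\one_\omega$ needs a time at least $a^2/2$ to be
controlled from a strip at distance $a$ from $\{x=0\}$. This value is sharp \cite{BMM,BDE}.
When $x$ is replaced by $q(x)$, it becomes the normalized Agmon distance
$q'(0)^{-1}\int_0^aq$, see \cite{BDE}. Some non-rectangular regions are treated in
\cite{DK,DKR}.

Tamekue \cite{Ta} studied a curved model, the Grushin operator of $\mathbb S^2$. For the
control region $\{a<|x|<b\}$, where $x$ is the latitude, he obtained null controllability in
large time and the lower bound $\log(1/\cos a)$. This bound is now known to be sharp, even for
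one crown; see \cite[Section 2.3]{BHT} and the reference there. Boulard, Hayat and Tr\'elat
\cite{BHT} recently removed separation of variables on almost-Riemannian surfaces. They compute
the minimal time when the structure is analytic near the singular circles and the uncontrolled
collars around them are thin enough.

Much less is known on contact manifolds, where ellipticity fails at every point. Beauchard and
Cannarsa \cite{BC} proved that the Heisenberg heat equation has a positive minimal time. Its
value for a slab observed from one side, a problem that separates into one-dimensional ones, is
computed in \cite{BDE}. We know of no exact value for a contact structure beyond such slabs.
For general analytic sub-Laplacians, Laurent and L\'eautaud \cite{LL} obtained quantitative
approximate controllability.

\subsection{Setting, main results and strategy of proofs}
Let $X$ be a closed connected three-manifold, and let $H\subset TX$ be an oriented contact
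plane field with a smooth metric. Let $\eta$ be the contact form with kernel $H$ for which
$d\eta|_H$ is the area form, $R$ its Reeb field, and $\mu=|\eta\wedge d\eta|$ the Popp measure.
The sub-Laplacian is $\cL=\operatorname{div}_\mu\nabla_H$.

We assume that the structure is \emph{K-contact}: the Reeb flow preserves the metric of $H$.
Every closed oriented Riemannian surface is the base of a circle bundle of this kind. The class
contains the Heisenberg nilmanifolds, the CR sphere, Seifert fibrations over orbifolds, and
structures with non-periodic Reeb flow. A set or a function is called \emph{invariant} if it is
invariant under the Reeb flow.

Throughout, $\omega\subset X$ is an invariant Borel set with $\mu(\omega)>0$, unless stated
otherwise. We study
\begin{equation}\label{eq:heat}
\partial_tf-\cL f=u\one_\omega\quad\text{in }(0,T)\times X,\qquad f|_{t=0}=f_0 .
\end{equation}
This equation is \emph{null controllable in time $T$} if each $f_0\in L^2(X)$ can be steered to
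$f(T)=0$ by some $u\in L^2((0,T)\times X)$.

Let $(B_t)$ be the diffusion with generator $\cL$, and set
\begin{equation}\label{eq:defV}
\tau_\omega=\inf\Big\{t>0:\int_0^t\one_\omega(B_{t'})\,dt'>0\Big\},\qquad
V(x)=\mathbb E_x[\tau_\omega],\qquad T_\omega=\max_XV .
\end{equation}
The time $\tau_\omega$ is the penetration time of Kac's potential theory \cite{St}. For open
$\omega$ it is the usual hitting time. If $\omega$ is open with smooth boundary, $V$ is the
torsion function of the uncontrolled region:
\[
-\cL V=1\ \text{ in }X\setminus\overline\omega,\qquad V=0\ \text{ on }\overline\omega .
\]
Lemma~\ref{lem:V} gives an analytic description of $V$ for every $\omega$, and shows that the
maximum in \eqref{eq:defV} is finite and attained.

\begin{Main}\label{thm:1}
Let $T>0$. Equation \eqref{eq:heat} is null controllable in time $T$ if and only if
$T>T_\omega$.
\end{Main}

We prove a more precise statement on the adjoint equation. For $k\in\mathbb R$, let
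$\cH_k=\{g\in L^2(X):Rg=ikg\}$. When $\cH_k\ne\{0\}$, let $C_k(T)$ be the best constant in
\begin{equation}\label{eq:obs}
\|e^{T\cL}g_0\|_{L^2(X)}\le C_k(T)\,\|e^{t\cL}g_0\|_{L^2((0,T)\times\omega)},
\qquad g_0\in\cH_k .
\end{equation}

\begin{Main}\label{thm:2}
Let $T>0$.
\begin{enumerate}
\item[(i)] If $T_\omega>0$, there are $c>0$ and a sequence $k\to+\infty$ along which
$C_k(T)\ge c\,k^{1/8}e^{k(T_\omega-T)}$.
\item[(ii)] For every $\varepsilon>0$ there is $C>0$ such that
$C_k(T)\le Ce^{|k|(T_\omega-T+\varepsilon)}$ for all $k$.
\end{enumerate}
\end{Main}

On a circle bundle, $-\cL|_{\cH_k}$ is the magnetic Laplacian of the base with constant field
$k$. Thus Theorem~\ref{thm:2} also gives the exact exponential cost of the magnetic heat
equation in a strong field, on any closed oriented surface. For the flat plane, spectral
inequalities with explicit dependence on the field are proved in \cite{PT}.

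As in \cite{BCG,BDE,Ta}, we compare cost and dissipation at each frequency. For $k>0$, the
slowest modes are the CR functions, which decay like $e^{-kt}$. The proof has two parts.
\begin{enumerate}
\item We construct CR functions that are smaller on $\omega$ than on $X$ by a factor
$e^{-kT_\omega}$. They replace the highest weight spherical harmonics of \cite{Ta}.
\item We show that no solution hides better from $\omega$. A parabolic Carleman estimate would
require a convexity that $V$ does not have. We use only first order inequalities, which involve
the Laplacian of the weight and no other second derivative. Chaining them gives an estimate for
a polynomial in $\cL$, of relative size $1/k$ on the low spectrum. We iterate it
$k/\sqrt{\log k}$ times. This makes the remainder smaller than any exponential $e^{-Ck}$, at a
cost $e^{o(k)}$.
\end{enumerate}

Several ingredients come from other fields. The role of extremal subharmonic functions in the
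growth of holomorphic sections is classical, see e.g.\ \cite{Be}. The torsion function also
governs the lowest Dirichlet eigenvalue of the Pauli operator \cite{HP}. For the clustering of
the spectrum into Landau levels, see \cite{Ch}. In the first part we use H\"ormander's $L^2$
method with singular weights \cite{Ho}, twisted as in \cite{DF,BeCh}. The idea of refining a
rough estimate by separating slow and fast modes also appears in \cite{BHT}.

\subsection{Comments and open questions}
\paragraph{The Heisenberg equation.}
Let $\cL=\partial_x^2+(\partial_y+x\partial_z)^2$ on a nilmanifold. Let $X\setminus\omega$ be
the preimage of a smooth domain of the flat base torus. Then $T_\omega$ equals $a^2/2$ for a
strip of half-width $a$, $a^2/4$ for a disc of radius $a$, and $a^2b^2/(2a^2+2b^2)$ for an
ellipse with semi-axes $a,b$. So the minimal time is not a function of the largest distance to
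$\omega$.

\paragraph{The spherical Grushin equation.}
Take $X=SO(3)$, with the right-invariant fields generating the rotations about the first two
axes as an orthonormal frame of $H$. The map $A\mapsto Ae_3$ intertwines $\cL$ with the
operator of \cite{Ta}. The latitude $x$ lifts to an invariant function, and
$\cL F(x)=(\cos x\,F')'/\cos x$. For $\omega=\{|x|>a\}$ we find $V=\log(\cos x/\cos a)$ on
$\{|x|\le a\}$. Averaging controls over the fibres gives null controllability on $\mathbb S^2$
for $T>\log(1/\cos a)$. Thus the Agmon distance in \cite{Ta} is the mean exit time from the
equatorial band.

\paragraph{Thin tubes.}
Let $\Gamma$ be a closed Reeb orbit of minimal period $L$, and let $\omega$ be the tube of
radius $r$ around it. Then
\[
T_\omega=\frac{\mu(X)}{2\pi L}\log\frac1r+O(1)\qquad(r\to0).
\]
Indeed, let $G_\Gamma$ be an invariant solution of
$\cL G_\Gamma=\mu(X)L^{-1}\delta_\Gamma-1$. It equals
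$\frac{\mu(X)}{2\pi L}\log\operatorname{dist}(\cdot,\Gamma)+O(1)$, and $V-G_\Gamma$ is harmonic
outside the tube.

\paragraph{Dense sets.}
On the CR sphere, choose a dense sequence of Hopf fibres $\Gamma_j$, normalize
$\max G_{\Gamma_j}=0$, and put $G=\sum_{j\ge1}2^{-j}G_{\Gamma_j}$. The set $\omega=\{G<-A\}$ is
open and dense. Yet $V\ge G+A$ almost everywhere, by the comparison principle for
\eqref{eq:Vrho} below. So open dense sets can have arbitrarily large minimal time, and $\omega$
cannot be replaced by its closure in Theorem~\ref{thm:1}.

\paragraph{Open questions.}
For a set that is not invariant, comparison with invariant subsets and supersets gives bounds
on the minimal time, but we do not obtain its value. We do not treat contact structures without
symmetry. In dimension $2n+1\ge5$, the natural candidate for $V$ is a plurisubharmonic extremal
function. Our proof does not extend, because \eqref{eq:C2} has no analogue there.

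\subsection{Structure of the paper}
Section~\ref{s:2} describes $V$, reduces Theorem~\ref{thm:1} to Theorem~\ref{thm:2}, and gives
a rough observability estimate. Section~\ref{s:3} rewrites the equation of each Fourier
component with ladder operators. Section~\ref{s:4} contains the Carleman estimate. The negative
and positive statements of Theorem~\ref{thm:2} are proved in Section~\ref{s:5}.

\section{Well-posedness, Fourier decomposition and the mean hitting time}\label{s:2}
We give $X$ the Riemannian metric which extends that of $H$ and makes $R$ a unit normal to $H$.
Its volume is $\mu$, its Laplacian is $\Delta=\cL+R^2$, and the Reeb flow acts by isometries.
Balls, distances, gradients and Sobolev spaces refer to this metric, and $\|\cdot\|$ is the
norm of $L^2(X,\mu)$.

A small disc $S$ transverse to $R$ carries the quotient metric. In a flow box over $S$, the
measure $\mu$ is the product of the area of $S$ and the flow time. On invariant functions,
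$\cL=\Delta$ acts as the Laplacian of $S$.

\subsection{Fourier decomposition and uniform observability}
The skew-symmetric operator $R$ commutes with $\Delta$, so $L^2(X)$ has an orthonormal basis of
smooth joint eigenfunctions. In this basis $\cL$ is diagonal and nonpositive. It therefore
generates a self-adjoint contraction semigroup, and \eqref{eq:heat} is well posed. Moreover
$L^2(X)=\bigoplus_k\cH_k$, where $k$ runs over a countable, possibly dense, subset of
$\mathbb R$.

By the usual duality, null controllability in time $T$ is equivalent to an inequality of the
form \eqref{eq:obs} for all $g_0\in L^2(X)$. Multiplication by $\one_\omega$ commutes with the
flow, so the spaces $\cH_k$ are also orthogonal in $L^2(\omega)$. Hence null controllability in
time $T$ is equivalent to $\sup_kC_k(T)<\infty$, and \emph{Theorem~\ref{thm:2} implies
Theorem~\ref{thm:1}}. Complex conjugation gives $C_{-k}=C_k$, so from now on $k\ge0$.

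\begin{Lem}\label{lem:rough}
There is $C>0$ such that, for all $k$, $g_0\in\cH_k$ and $0<t_0\le1$,
\[
\|e^{t_0\cL}g_0\|\le e^{C/t_0+k^2t_0}\,\|e^{t\cL}g_0\|_{L^2((0,t_0)\times\omega)} .
\]
\end{Lem}
\begin{proof}
Since $\mu(\omega)>0$, \cite[Theorem 1]{BM} gives
$\|\phi\|\le Ce^{C\Lambda}\|\phi\|_{L^2(\omega)}$ for every sum $\phi$ of eigenfunctions of
$-\Delta$ with eigenvalues at most $\Lambda^2$. By the Lebeau--Robbiano method in the form of
\cite[Theorem 2.2]{Mi}, this spectral inequality implies
\[
\|e^{t_0\Delta}g_0\|\le e^{C/t_0}\|e^{t\Delta}g_0\|_{L^2((0,t_0)\times\omega)},
\qquad g_0\in L^2(X),\quad 0<t_0\le1 .
\]
On $\cH_k$ we have $e^{t\Delta}=e^{-k^2t}e^{t\cL}$, and the lemma follows.
\end{proof}

\subsection{The mean hitting time}
For an invariant Borel set $F$ of positive measure and $\rho>0$, let $V_{F,\rho}$ be the unique
solution of
\begin{equation}\label{eq:Vrho}
(-\Delta+\rho\one_F)V_{F,\rho}=1 .
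\end{equation}
It lies in $W^{2,4}(X)\subset C^1(X)$, and it is invariant by uniqueness. By the maximum
principle it is nonnegative, and nonincreasing in $\rho$ and in $F$. In particular
$\cL V_{F,\rho}$ is bounded, and
\begin{equation}\label{eq:LV}
\cL V_{F,\rho}\ge-1\ \text{ a.e.\ in }X,\qquad\cL V_{F,\rho}=-1\ \text{ a.e.\ outside }F .
\end{equation}
We write $V_\rho=V_{\omega,\rho}$. We shall also use the sets of uniform density points
\begin{equation}\label{eq:Fj}
F_j=\big\{x\in\omega:\ \mu(\omega\cap B(x,r))\ge\tfrac12\mu(B(x,r))
\text{ for all }0<r\le1/j\big\}.
\end{equation}
They are Borel and invariant. By Lebesgue's theorem they increase to $\omega$, up to a null set.

\begin{Lem}\label{lem:V}
As $\rho\to\infty$, $V_\rho$ decreases pointwise to $V$. The function $V$ is bounded, upper
semicontinuous, and zero almost everywhere on $\omega$. For every $\varepsilon>0$ there are $j$
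and $\rho$ such that $\max V_{F_j,\rho}<T_\omega+\varepsilon$.
\end{Lem}
\begin{proof}
The diffusion generated by $\Delta$ is obtained by moving $B_t$ along the Reeb flow by an
independent real Brownian motion. This does not change the time spent in $\omega$. So the
Feynman--Kac formula reads
\[
V_\rho(x)=\mathbb E_x\int_0^\infty\exp\Big(-\rho\int_0^t\one_\omega(B_{t'})\,dt'\Big)dt ,
\]
and dominated convergence gives $V_\rho\downarrow V$. Thus $V$ is bounded and upper
semicontinuous. The compact sets $\{V_\rho\ge c\}$ are nested, so $\max V_\rho\to T_\omega$.
Integrating \eqref{eq:Vrho} gives $\int_\omega V_\rho\,d\mu=\mu(X)/\rho$, whence $V=0$ a.e.\ on
$\omega$.

Finally, fix $\rho$. For large $j$ the functions $V_{F_j,\rho}$ are uniformly bounded, and
\[
(-\Delta+\rho\one_\omega)(V_{F_j,\rho}-V_\rho)
=\rho\one_{\omega\setminus F_j}V_{F_j,\rho}\longrightarrow0\quad\text{in }L^2(X).
\]
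Hence $V_{F_j,\rho}\to V_\rho$ in $H^2(X)\subset C^0(X)$.
\end{proof}

\section{The Fourier components in terms of ladder operators}\label{s:3}
\subsection{The ladder operators}
Because the structure is K-contact, $H$ has local positive orthonormal frames $(X_1,X_2)$
commuting with $R$. Write $[X_1,X_2]=c_1X_1+c_2X_2-R$, and put
\[
Z=X_1+iX_2,\qquad\gamma=\operatorname{div}_\mu Z=-c_2+ic_1 .
\]
Then $R\gamma=0$, and
\begin{equation}\label{eq:Z}
[Z,\bar Z]=\bar\gamma Z-\gamma\bar Z+2iR,\qquad(\bar Z+\bar\gamma)Z=\cL-iR .
\end{equation}
Another such frame gives $Z'=e^{i\vartheta}Z$ and $\gamma'=e^{i\vartheta}(\gamma+iZ\vartheta)$,
with $R\vartheta=0$.

A \emph{section of degree} $m\in\mathbb Z$ assigns to each frame a function $u$, with the rule
$u'=e^{im\vartheta}u$. Let $\cE^m_k$ be the space of smooth sections of degree $m$ with
$Ru=iku$. In particular $\cE_k^0=\cH_k\cap C^\infty(X)$. For $u$ of degree $m$, set
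\[
Du=(Z-m\gamma)u,\qquad D^*u=-(\bar Z+m\bar\gamma)u .
\]
By the rule for $\gamma'$, these are globally defined differential operators, which raise and
lower the degree by one. They commute with $R$, are formally adjoint to each other, and obey
the Leibniz rule. Expanding with \eqref{eq:Z} gives
\begin{equation}\label{eq:comm}
DD^*-D^*D=2k+2mK\quad\text{on }\cE^m_k,\qquad
K:=-\tfrac12(Z\bar\gamma+\bar Z\gamma)-|\gamma|^2 .
\end{equation}
The invariant function $K$ is globally defined; it is the Gauss curvature of the local
quotients. We write $\Box=D^*D$. By \eqref{eq:Z},
\begin{equation}\label{eq:box}
-\cL=\Box+k,\qquad-\Delta=\Box+k+k^2\qquad\text{on }\cE_k^0 .
\end{equation}

In each degree, $\Box-R^2$ is elliptic, symmetric, and commutes with $R$. So the $L^2$ closure
of $\cE_k^m$ has an orthonormal basis of smooth eigensections of $\Box$. The eigenvalues are
nonnegative, discrete and of finite multiplicity. A function $s$ with $Ds=0$ is called a
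\emph{CR function}. The CR functions in $\cE^0_k$ form the finite-dimensional space
$\ker\Box$.

\subsection{Landau levels}
For an integer $J\ge1$, define on $\cE^0_k$
\[
P_J=\prod_{j=0}^{J-1}(\Box-2jk).
\]
The next two lemmas show that $P_J$ is small on the low spectrum, and that it nearly factors
into first order operators.

\begin{Lem}\label{lem:cluster}
Let $k>J(J+1)\|K\|_\infty$, and let $\lambda\le(2J-1)k$ be an eigenvalue of $\Box$ on
$\cE_k^0$. Then $|\lambda-2jk|\le j(j+1)\|K\|_\infty$ for some $0\le j<J$. In particular
$\prod_{j<J}|\lambda-2jk|\le C_Jk^{J-1}$.
\end{Lem}
\begin{proof}
Put $\lambda_0=\lambda$. Suppose that $\Box u=\lambda_mu$, with $0\ne u\in\cE_k^m$ and
$\lambda_m>0$. Then $Du\neq0$, and \eqref{eq:comm} gives
\[
\big(\Box+2k+2(m+1)K\big)Du=DD^*Du=\lambda_mDu .
\]
So $\Box$ has an eigenvalue $\lambda_{m+1}$ on $\cE_k^{m+1}$ within $2(m+1)\|K\|_\infty$ of
$\lambda_m-2k$. As long as this process continues,
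$|\lambda-2mk-\lambda_m|\le m(m+1)\|K\|_\infty$. It cannot reach $m=J$, since $\lambda_J$ would
be negative. Hence $\lambda_j=0$ for some $j<J$.
\end{proof}

From \eqref{eq:comm} and the Leibniz rule we obtain, on $\cE^m_k$,
\begin{equation}\label{eq:order}
D(D^*)^a=(D^*)^aD+2ak\,(D^*)^{a-1}+\sum_{a'<a}c_{a'}(D^*)^{a'} ,
\end{equation}
where the $c_{a'}$ are smooth invariant sections, which depend on $a$ and $m$ but not on $k$.
Let $\cR_J$ be the set of finite sums of operators $k^lc\,(D^*)^aD^b$ on $\cE^0_k$, where
$c\in\cE_0^{a-b}$ is independent of $k$, and
\[
0\le a,b\le J,\qquad l\ge0,\qquad2l+a+b\le2J-2 .
\]

\begin{Lem}\label{lem:factor}
We have $P_J-(D^*)^JD^J\in\cR_J$.
\end{Lem}
\begin{proof}
The difference is zero for $J=1$. Taking $a=J$ in \eqref{eq:order} gives
\[
(\Box-2Jk)(D^*)^JD^J-(D^*)^{J+1}D^{J+1}\in\cR_{J+1}.
\]
By \eqref{eq:order} again, composing $k^lc\,(D^*)^aD^b$ on the left with $D$ raises $b$ and
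$2l+a+b$ by at most one, and does not raise $a$. Composing with $D^*$ raises $a$ and $2l+a+b$
by at most one, and leaves $b$ unchanged. So $(\Box-2Jk)\cR_J\subset\cR_{J+1}$, and we conclude
by induction.
\end{proof}

\section{A global Carleman estimate for large frequencies}\label{s:4}
For $F\subset X$, we write $|u|_{F,J}=\sup_F\sum_{i\le2J}|\nabla^iu|$.

\begin{Prop}\label{prop:carleman}
Let $F$ be a Borel set. Let $\beta\in W^{2,4}(X)$ be nonnegative and invariant, with
$\cL\beta\in L^\infty(X)$. Assume that $\cL\beta\le-1-\sigma$ a.e.\ outside $F$, for some
$\sigma>0$. Then for every $J\ge1$ there are $C_0,k_0\ge1$ such that
\begin{equation}\label{eq:carleman}
\|e^{-k\beta}u\|\le C_0k^{-J}\|e^{-k\beta}P_Ju\|+C_0|u|_{F,J},
\qquad k\ge k_0,\quad u\in\cE_k^0 .
\end{equation}
\end{Prop}

The point is that the condition on $\beta$ does not depend on $J$, so the same weight serves
for all Landau levels. We start with two first order inequalities.

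\begin{Lem}\label{lem:first}
Let $\varphi\in W^{2,4}(X)$ be real and invariant, and let $v\in\cE^m_k$. Then
\begin{align}
\|e^\varphi Dv\|^2&\ge2\int_X(\cL\varphi-k-mK)\,e^{2\varphi}|v|^2d\mu,\label{eq:C1}\\
\|e^\varphi D^*v\|^2&\ge2\int_X(\cL\varphi+k+mK)\,e^{2\varphi}|v|^2d\mu.\label{eq:C2}
\end{align}
The same holds with $e^bv$ in place of $v$, if $b\in W^{2,4}(X)$ is real and invariant.
\end{Lem}
\begin{proof}
Regularizing with $e^{t\Delta}$, we may assume that $\varphi$ and $b$ are smooth. Then
$e^bv\in\cE^m_k$, so it is enough to treat $v$. Put
$D_\varphi=e^\varphi De^{-\varphi}=D-(D\varphi)$. Its adjoint is
$D_\varphi^*=e^{-\varphi}D^*e^\varphi=D^*+(D^*\varphi)$. Since
$D^*D\varphi=DD^*\varphi=-\cL\varphi$, \eqref{eq:comm} gives
\[
\|D_\varphi w\|^2-\|D_\varphi^*w\|^2=2\int_X(\cL\varphi-k-mK)|w|^2d\mu,\qquad w\in\cE^m_k .
\]
Taking $w=e^\varphi v$ yields \eqref{eq:C1}. The identity for $-\varphi$, with the same $w$,
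yields \eqref{eq:C2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:carleman}]
Constants do not depend on $k$ or $u$. Take $\varphi=-k\beta\le0$. For $|m|\le J$ and $k$ large,
\[
2\big(\cL\varphi\pm(k+mK)\big)\ge\sigma k-Ck\one_F\quad\text{a.e.}
\]
So, for $v\in\cE_k^m$ and $D^\sharp\in\{D,D^*\}$, Lemma~\ref{lem:first} gives
\begin{equation}\label{eq:step}
\|e^\varphi v\|\le Ck^{-1/2}\|e^\varphi D^\sharp v\|+C\|v\|_{L^2(F)} .
\end{equation}
For $0\le a,b\le J$, put $\nu_{a,b}=k^{-(a+b)/2}\|e^\varphi(D^*)^aD^bu\|$. We apply
\eqref{eq:step} to $v=(D^*)^aD^bu$, which satisfies $\|v\|_{L^2(F)}\le C|u|_{F,J}$. The choice
$D^\sharp=D^*$ gives
\begin{equation}\label{eq:up}
\nu_{a,b}\le C\big(\nu_{a+1,b}+|u|_{F,J}\big)\qquad(a<J).
\end{equation}
The choice $D^\sharp=D$, together with \eqref{eq:order}, gives
\[
\nu_{a,b}\le C\Big(\nu_{a,b+1}+\sum_{a'<a}\nu_{a',b}+|u|_{F,J}\Big)\qquad(b<J).
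\]
By induction on $a$, the last inequality implies
$\nu_{a,b}\le C(\sum_{a'\le a}\nu_{a',b+1}+|u|_{F,J})$. We use this to raise $b$ to $J$, and
then \eqref{eq:up} to raise $a$ to $J$. Thus
\[
\max_{a,b}\nu_{a,b}\le C\big(\nu_{J,J}+|u|_{F,J}\big).
\]
On the other hand, Lemma~\ref{lem:factor} gives
\[
\nu_{J,J}\le k^{-J}\|e^\varphi P_Ju\|+Ck^{-1}\max_{a,b}\nu_{a,b}.
\]
For large $k$ the last term is absorbed. Since $\nu_{0,0}=\|e^{-k\beta}u\|$, this proves
\eqref{eq:carleman}.
\end{proof}

The observation term in \eqref{eq:carleman} contains derivatives. They can be removed at
density points of $\omega$.

\begin{Lem}\label{lem:density}
Let $F$ be one of the sets \eqref{eq:Fj}, and let $p>2J$ be an integer. There are $C,r_0>0$
such that, for all $u\in C^\infty(X)$ and $0<r\le r_0$,
\[
|u|_{F,J}\le C\big(r^{-2J-2}\|u\|_{L^2(\omega)}+r^{p-2J}\|u\|_{C^p(X)}\big).
\]
\end{Lem}
\begin{proof}
Let $B_1$ be the unit ball of $\mathbb R^3$, and let $c>0$. There is $C$ such that
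$\|P\|_{C^{2J}(B_1)}\le C\|P\|_{L^2(E)}$ for all polynomials $P$ of degree less than $p$ and
all $E\subset B_1$ with $|E|\ge c$. Otherwise, by compactness, some $P\ne0$ would satisfy
$\|P\|_{L^2(E_i)}\to0$ with $|E_i|\ge c$. This is impossible, because
$|\{|P|<t\}\cap B_1|\to0$ as $t\to0$.

Let $x\in F$, and let $P$ be the Taylor polynomial of degree $p-1$ at $0$ of
$y\mapsto u(\exp_x(ry))$. The Taylor remainder on $B_1$ is at most $Cr^p\|u\|_{C^p}$. For small
$r$, the set $E=\{y\in B_1:\exp_x(ry)\in\omega\}$ has measure bounded below, uniformly in $x$
and $r$. Hence
\[
\|P\|_{C^{2J}(B_1)}\le C\big(r^{-3/2}\|u\|_{L^2(\omega)}+r^p\|u\|_{C^p}\big),
\]
and the lemma follows by undoing the scaling.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{s:5}
In this section we write $M=T_\omega$.

\subsection{Proof of the negative statement}
Assume $M>0$, and let $x_0$ be a point with $V(x_0)=M$. For $N\ge1$, define
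\[
\Phi=NV+\tfrac14\log(V+1/N).
\]
The logarithmic term is what allows us to reach the critical time.

\begin{Prop}\label{prop:CR}
There are constants $A,C>0$, a sequence $k\to\infty$, and CR functions $s\in\cE_k^0$ such that,
with $N=k-A$,
\[
|s(x_0)|\ge\tfrac12,\qquad\int_X|s|^2e^{-2\Phi}d\mu\le Ck^{1/4}e^{-2NM}.
\]
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:2}(i), assuming Proposition~\ref{prop:CR}]
By Lemma~\ref{lem:V}, $e^{-2\Phi}=N^{1/2}$ a.e.\ on $\omega$. Hence
$\|s\|^2_{L^2(\omega)}\le Ck^{-1/4}e^{-2kM}$.

By \eqref{eq:box}, $\cL s=-ks$. So the invariant function $|s|^2$ satisfies
$\cL|s|^2\ge-2k|s|^2$. We apply the local maximum principle for subsolutions
\cite[Theorem 9.20]{GT} on a transverse disc of radius $k^{-1/2}$ centred at $x_0$. It bounds
$|s(x_0)|^2$ by a constant times the mean of $|s|^2$ on this disc. Thus $1/4\le Ck\|s\|^2$.
Since $e^{t\cL}s=e^{-kt}s$,
\[
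C_k(T)^2\ge\frac{2k\,e^{-2kT}\|s\|^2}{\|s\|^2_{L^2(\omega)}}
\ge c\,k^{1/4}e^{2k(M-T)}.\qedhere
\]
\end{proof}

We obtain $s$ by correcting a local model, using the following twisted $L^2$ estimate.

\begin{Lem}\label{lem:L2}
Let $1\le N\le k$, and let $\kappa>0$ be a continuous function on $X$. Let $\psi$ be the limit
of a nonincreasing sequence of smooth real invariant functions $\psi_j$ such that
\[
k-N-\|K\|_\infty+\cL\psi_j\ge\kappa .
\]
Then for every $u\in\cE_k^0$ there is a CR function $s\in\cE^0_k$ with
\[
\int_X|u-s|^2e^{-2\Phi-2\psi}d\mu\le I:=\int_X\kappa^{-1}|Du|^2e^{-2\Phi-2\psi}d\mu .
\]
\end{Lem}
\begin{proof}
We may assume $I<\infty$. Fix $j$, take $\rho=j$, and put
\[
\ell=\log(V_\rho+1/N),\qquad\varphi=\varphi_j=NV_\rho+\tfrac14\ell+\psi_j .
\]
The functions $\varphi_j$ decrease to $\Phi+\psi$. Let $\alpha\in\cE_k^1$. We apply
\eqref{eq:C2} to $e^{\ell/2}\alpha$, with the weight $\varphi-\ell/2$. The left side is
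\[
\big\|e^\varphi\big(D^*\alpha+\tfrac12(D^*\ell)\alpha\big)\big\|^2
\le2\|e^\varphi D^*\alpha\|^2+\tfrac12\int_X|\nabla\ell|^2e^{2\varphi}|\alpha|^2d\mu .
\]
For the right side, we compute
\[
\cL(\varphi-\ell/2)=\Big(N-\frac1{4(V_\rho+1/N)}\Big)\cL V_\rho
+\tfrac14|\nabla\ell|^2+\cL\psi_j\ge-N+\tfrac14|\nabla\ell|^2+\cL\psi_j .
\]
Here we used \eqref{eq:LV} and the fact that the coefficient of $\cL V_\rho$ lies in $[0,N]$.
The gradient terms cancel, and we get
\[
\|e^\varphi D^*\alpha\|^2\ge\int_X\kappa\,e^{2\varphi}|\alpha|^2d\mu .
\]
Since $\varphi\ge\Phi+\psi$, the Cauchy--Schwarz inequality now gives
$|\langle Du,\alpha\rangle|^2\le I\,\|e^\varphi D^*\alpha\|^2$.

By the Riesz theorem there is $h\in\cH_k$ with $\|e^{-\varphi}h\|^2\le I$ and
$\langle h,D^*\alpha\rangle=\langle u,D^*\alpha\rangle$ for all $\alpha\in\cE^1_k$. Then
$s_j=u-h$ is orthogonal to every eigenfunction of $\Box=D^*D$ with nonzero eigenvalue. So $s_j$
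is a CR function in $\cE^0_k$. As $\varphi_j\le\varphi_1$, the sequence $(s_j)$ is bounded in
the finite-dimensional space $\ker\Box$. A subsequence converges uniformly, and Fatou's lemma
concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:CR}]
The closure of the Reeb flow in the isometry group of $X$ is a compact torus $\TT$, which
preserves $\eta$. Continuous invariant functions are $\TT$-invariant, and therefore so is
$V=\lim V_\rho$. Since $V$ is not constant, the orbit $\Gamma=\TT x_0$ has dimension one or
two. Fix $\zeta\in C_c^\infty((-1,1);[0,1])$ with $\zeta=1$ on $[-\frac12,\frac12]$.

\medskip\noindent\textbf{First case: $\Gamma$ is a closed Reeb orbit.}
Let $L$ be its minimal period, and take $k\in(2\pi/L)\mathbb N$ large. Let $d$ be the distance
to $\Gamma$. Put $r=c_0k^{-1/2}$, where $c_0\in(0,1)$ is a small constant. We claim that, for
$1\le N\le k$,
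\begin{equation}\label{eq:int}
\int_{\{d<r\}}e^{-2\Phi}d\mu\le Cr^2e^{-2NM}.
\end{equation}
We use the following fact \cite[Section 4.4]{Ho}. There is an absolute constant $C$ such that
$\int_{|z|<1/2}e^{-w}\le C$ for every subharmonic function $w$ on the unit disc with $w(0)=0$
and $w<1$.

Let $z$ be an isothermal coordinate centred at $x_0$ on a transverse disc. By \eqref{eq:LV} and
monotone convergence, $V+C'|z|^2$ is subharmonic for some constant $C'$. Choose $C''$ such that
$\{d<r\}$ corresponds to a subset of $\{|z|<C''r/2\}$. The function
\[
w(z)=3N\big(V(C''rz)-M+C'|C''rz|^2\big)
\]
is subharmonic and vanishes at $0$. Because $V\le M$, it is less than $1$ on the unit disc if
$c_0$ is small. It follows that $\int_{\{d<r\}}e^{3N(M-V)}d\mu\le Cr^2$. Moreover
$(V+1/N)^{-1/2}\le Ce^{N(M-V)}$, as one sees by separating the cases $V\ge M/2$ and $V<M/2$.
Thus $e^{-2\Phi}\le Ce^{-2NM}e^{3N(M-V)}$, and \eqref{eq:int} follows.

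Next, let $\varrho$ be a smooth invariant function, equal to $d^2$ near $\Gamma$ and positive
outside $\Gamma$. On the transverse disc, $d$ is the distance to the centre. So near $\Gamma$
we have $|\nabla\varrho|^2=4\varrho$ and $\cL\varrho=4+O(\varrho)$. Hence, uniformly on $X$ and
for $0<t\le1$,
\[
\cL\log(\varrho+t^2)=\frac{4t^2}{(\varrho+t^2)^2}+O(1).
\]
If $A$ is a large enough constant, Lemma~\ref{lem:L2} therefore applies with $N=k-A$ and
\[
\psi_j=\tfrac12\log(\varrho+j^{-2})+\tfrac18\log(\varrho+r^2),\qquad
\kappa=1+\frac{r^2}{2(\varrho+r^2)^2}.
\]

Let $\theta$ be the nearest point projection from a thin tube onto
$\Gamma\simeq\mathbb R/L\mathbb Z$. Then $R\theta=1$, and $d\theta=\eta$ at the points of
$\Gamma$, so $|D\theta|\le Cd$. The function $u=\zeta(d/r)e^{ik\theta}$ belongs to $\cE^0_k$.
It is supported in $\{d<r\}$, where
\[
|Du|\le Cd/r^2,\qquad\kappa^{-1}\le8r^2,\qquad e^{-2\psi}\le d^{-2}r^{-1/2}.
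\]
By Lemma~\ref{lem:L2} and \eqref{eq:int}, there is a CR function $s\in\cE^0_k$ with
\[
\int_X|u-s|^2e^{-2\Phi-2\psi}d\mu\le Cr^{-1/2}e^{-2NM}\le Ck^{1/4}e^{-2NM}.
\]
The function $\Phi$ is bounded, and $e^{-2\psi}$ is not integrable near $x_0$. So
$s(x_0)=u(x_0)$, which has modulus one. Finally, $\psi$ is bounded above uniformly in $k$.
The last inequality and \eqref{eq:int} thus give the required bound on $s$.

\medskip\noindent\textbf{Second case: $\Gamma$ is a two-dimensional torus.}
In this case the constants $C$ do not depend on $A$ or $k$. An element of $\TT$ which fixes
$x_0$ fixes $\Gamma$ pointwise and preserves the orientation of $X$. So it is the identity.
A tube around $\Gamma$ is therefore the product of $\TT$ and an interval. We parametrize the
interval by a coordinate $y$ with $\cL y=0$ and $y=0$ on $\Gamma$. Invariant functions on the
tube are functions of $y$, and $\cL F(y)=|\nabla y|^2F''(y)$.

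By \eqref{eq:LV}, $V+Cy^2$ is convex. Since $V$ is maximal at $y=0$, we get $V'(0)=0$ and
$V\ge M-Cy^2$. Fix $y_0>0$ such that $V\ge M/2$ for $|y|\le y_0$.

The characters $\mathbf e$ of $\TT\simeq\Gamma$ satisfy $d\mathbf e=i\mathbf e\,\xi$, where
$\xi$ runs over a lattice in the space of translation invariant forms. Choose lattice points at
bounded distance from the large multiples of $\eta|_\Gamma$. This gives a sequence
$k=\xi(R)\to\infty$ with $\xi=k\eta|_\Gamma+O(1)$. Extend $\mathbf e$ to the tube by the
nearest point projection. Then $R\mathbf e=ik\mathbf e$. The normal to $\Gamma$ lies in $H$, so
$|D\mathbf e|\le C$ on $\Gamma$.

The equation $D(a(y)\mathbf e)=0$ is a linear ordinary differential equation for $a$. Its
solution with $a(0)=1$ satisfies $|a'(0)|\le C$. It defines a nowhere vanishing CR function
$s_0=a(y)\mathbf e$ on the tube. Applying \eqref{eq:Z} to a local branch of $\log s_0$ gives
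$\cL\log|a|=-k$.

Consequently $h=NV-\log|a|$ is a convex function of $y$, with $h(0)=NM$ and $|h'(0)|\le C$. So
$h(y)+C|y|$ is nondecreasing in $|y|$ on each side of $0$. On $\{|y|\le y_0\}$, the function
$|s_0|^2e^{-2\Phi}$ is comparable to $e^{-2h}$. Hence
\[
\int_{\{|y|<y_0\}}|s_0|^2e^{-2\Phi}d\mu\le CI_0,\qquad\text{where}\quad
I_0:=\int_{\{|y|<y_0/2\}}|s_0|^2e^{-2\Phi}d\mu\le Ce^{-2NM}.
\]
We apply Lemma~\ref{lem:L2} to $u=\zeta(y/y_0)s_0$, with $\psi=0$ and $\kappa=A-\|K\|_\infty$.
For $A$ large, it gives a CR function $s\in\cE^0_k$ with
$\int_X|u-s|^2e^{-2\Phi}d\mu\le I_0/4$. On the tube, $s/s_0$ is invariant and annihilated by
$D$, so it is a constant $c$. Then $|1-c|^2I_0\le I_0/4$. Thus $|s(x_0)|=|c|\ge1/2$, and
$\int_X|s|^2e^{-2\Phi}d\mu\le Ce^{-2NM}$.
\end{proof}

\subsection{Proof of the positive statement}
Fix $T>0$ and $\varepsilon\in(0,1)$. Lemma~\ref{lem:rough}, with $t_0=\min(1,T)$, bounds
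$C_k(T)$ uniformly on every bounded set of frequencies. It is therefore enough to prove the
following.

\begin{Prop}
For all sufficiently large $k$, we have $C_k(T)\le e^{k(M-T+4\varepsilon)}$.
\end{Prop}
\begin{proof}
By density, we may take for $g_0\in\cH_k$ a finite sum of eigenfunctions of $\Box$. Put
\[
\delta=\tfrac13\min(\varepsilon,T),\qquad v(t)=e^{-t\Box}g_0=e^{kt}e^{t\cL}g_0,\qquad
\cO=\|v\|_{L^2((0,3\delta)\times\omega)} .
\]
All constants and all terms $o(k)$ below are independent of $g_0$.

\medskip\noindent\textbf{Step 1: choice of the parameters.}
Lemma~\ref{lem:rough}, with $t_0=1/k\le\delta$, gives a constant $C_1>0$ such that
\begin{equation}\label{eq:apriori}
\|v(\delta)\|\le\|v(1/k)\|\le e^{C_1k}\cO .
\end{equation}
Fix an integer $J$ with $(2J-1)\delta\ge C_1$. By Lemma~\ref{lem:V}, we can choose $F=F_j$,
$\rho$ and a small $\sigma>0$ such that
\[
\beta=(1+\sigma)V_{F,\rho}\quad\text{satisfies}\quad0\le\beta\le M+\varepsilon .
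\]
By \eqref{eq:LV}, Proposition~\ref{prop:carleman} applies to $F$, $\beta$ and $J$. With its
constant $C_0$, define the polynomial $q(\lambda)=C_0\prod_{j<J}(\lambda/k-2j)$. Then
\eqref{eq:carleman} reads
\begin{equation}\label{eq:iter}
\|e^{-k\beta}u\|\le\|e^{-k\beta}q(\Box)u\|+C_0|u|_{F,J},\qquad u\in\cE^0_k .
\end{equation}
Let $n=\lceil k/\sqrt{\log k}\,\rceil$. Then $n/k\to0$, while $(n\log k)/k\to\infty$.

\medskip\noindent\textbf{Step 2: averaging in time.}
We use a cut-off of Ehrenpreis type. Let $\chi$ be the convolution of
$\frac2\delta\one_{[2\delta,5\delta/2]}$ with $nJ$ copies of $\frac k2\one_{[0,2/k]}$. It is a
probability density, supported in $[2\delta,3\delta]$ for large $k$. The derivative of each
small factor is a measure of total variation $k$. So
$\|\chi^{(l)}\|_{L^2}\le(2/\delta)^{1/2}k^l$ for $l\le nJ$. The functions
$\chi_i=q(\partial_t)^i\chi$ therefore satisfy
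\begin{equation}\label{eq:chi}
\|\chi_i\|_{L^2}\le(2/\delta)^{1/2}\Big(C_0\prod_{j<J}(1+2j)\Big)^{n}=e^{o(k)},
\qquad0\le i\le n .
\end{equation}
Put $w_0=\int\chi(t)v(t)\,dt$ and $w_i=q(\Box)^iw_0$. Since $\partial_tv=-\Box v$, integration
by parts gives $w_i=\int\chi_i(t)v(t)\,dt$. Applying \eqref{eq:iter} successively to
$w_0,\dots,w_{n-1}$, we obtain
\begin{equation}\label{eq:sum}
e^{-k(M+\varepsilon)}\|w_0\|\le\|w_n\|+C_0\sum_{i<n}|w_i|_{F,J}.
\end{equation}

\medskip\noindent\textbf{Step 3: the remainder $w_n$.}
We have $w_n=G(\Box)v(\delta)$, where
\[
G(\lambda)=q(\lambda)^n\int\chi(t)e^{-(t-\delta)\lambda}dt
=\int\chi_n(t)e^{-(t-\delta)\lambda}dt .
\]
Let $\lambda$ be an eigenvalue of $\Box$ on $\cE^0_k$. If $\lambda\le(2J-1)k$, the first
expression and Lemma~\ref{lem:cluster} give $|G(\lambda)|\le(C/k)^n$. This is at most
$e^{-C_1k}$ for large $k$. If $\lambda>(2J-1)k$, the second expression and \eqref{eq:chi} give
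$|G(\lambda)|\le e^{o(k)-\delta\lambda}\le e^{o(k)-C_1k}$. By \eqref{eq:apriori},
\begin{equation}\label{eq:rem}
\|w_n\|\le e^{o(k)}\cO .
\end{equation}

\medskip\noindent\textbf{Step 4: the observation terms.}
Fix an integer $p$ with $\varepsilon(p-2J)\ge(2J+2)C_1$. By \eqref{eq:box} and elliptic
regularity, $\|v(t)\|_{H^{2l}}\le C_lk^{2l}\|v(\delta)\|$ for every integer $l\ge0$ and
$t\ge2\delta$. Combining this with the Sobolev embedding, \eqref{eq:apriori} and
\eqref{eq:chi}, we get
\[
\|w_i\|_{C^p(X)}\le e^{C_1k+o(k)}\cO ,\qquad 0\le i\le n .
\]
The Cauchy--Schwarz inequality in time and \eqref{eq:chi} also give
$\|w_i\|_{L^2(\omega)}\le e^{o(k)}\cO$. Lemma~\ref{lem:density}, with
$r=e^{-\varepsilon k/(2J+2)}$, now yields
\begin{equation}\label{eq:obsw}
|w_i|_{F,J}\le e^{\varepsilon k+o(k)}\cO,\qquad0\le i\le n .
\end{equation}

\medskip\noindent\textbf{Step 5: conclusion.}
From \eqref{eq:sum}, \eqref{eq:rem} and \eqref{eq:obsw}, we get
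$\|w_0\|\le e^{k(M+2\varepsilon)+o(k)}\cO$. Since $\chi$ is a probability density on $[0,T]$,
we have $\int\chi(t)e^{-t\lambda}dt\ge e^{-T\lambda}$ for all $\lambda\ge0$. Hence
$\|v(T)\|\le\|w_0\|$. Finally,
$\cO\le e^{\varepsilon k}\|e^{t\cL}g_0\|_{L^2((0,T)\times\omega)}$. Therefore
\[
\|e^{T\cL}g_0\|=e^{-kT}\|v(T)\|\le
e^{k(M-T+3\varepsilon)+o(k)}\,\|e^{t\cL}g_0\|_{L^2((0,T)\times\omega)} .\qedhere
\]
\end{proof}

As $\varepsilon$ is arbitrary, this proves Theorem~\ref{thm:2}(ii), and with it
Theorem~\ref{thm:1}.

\begin{thebibliography}{99}
\bibitem{BC} K. Beauchard, P. Cannarsa, Heat equation on the Heisenberg group: observability
and applications, \emph{J. Differential Equations} 262 (2017).
\bibitem{BCG} K. Beauchard, P. Cannarsa, R. Guglielmi, Null controllability of Grushin-type
operators in dimension two, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{BDE} K. Beauchard, J. Dard\'e, S. Ervedoza, Minimal time issues for the observability
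of Grushin-type equations, \emph{Ann. Inst. Fourier} 70 (2020), 247--312.
\bibitem{BMM} K. Beauchard, L. Miller, M. Morancey, 2D Grushin-type equations: minimal time and
null controllable data, \emph{J. Differential Equations} 259 (2015).
\bibitem{Be} R. Berman, Bergman kernels and equilibrium measures for line bundles over
projective manifolds, \emph{Amer. J. Math.} 131 (2009).
\bibitem{BeCh} B. Berndtsson, P. Charpentier, A Sobolev mapping property of the Bergman kernel,
\emph{Math. Z.} 235 (2000).
\bibitem{BHT} V. Boulard, A. Hayat, E. Tr\'elat, Minimal time for heat observability on
almost-Riemannian surfaces, arXiv:2610.16568.
\bibitem{BM} N. Burq, I. Moyano, Propagation of smallness and control for heat equations,
\emph{J. Eur. Math. Soc.} 25 (2023); arXiv:1912.07402.
\bibitem{Ch} L. Charles, Landau levels on a compact manifold, \emph{Ann. H. Lebesgue} 7 (2024).
\bibitem{DKR} J. Dard\'e, A. Koenig, J. Royer, Null-controllability properties of the
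generalized two-dimensional Baouendi--Grushin equation with non-rectangular control sets,
\emph{Ann. H. Lebesgue} 6 (2023), 1479--1522.
\bibitem{DF} H. Donnelly, C. Fefferman, $L^2$-cohomology and index theorem for the Bergman
metric, \emph{Ann. of Math.} 118 (1983).
\bibitem{DK} M. Duprez, A. Koenig, Control of the Grushin equation: non-rectangular control
region and minimal time, \emph{ESAIM Control Optim. Calc. Var.} 26 (2020).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second
order}, 2nd ed., Springer, 1983.
\bibitem{HP} B. Helffer, M. Persson Sundqvist, On the semi-classical analysis of the
groundstate energy of the Dirichlet Pauli operator, arXiv:1605.04193.
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables},
3rd ed., North-Holland, 1990.
\bibitem{LL} C. Laurent, M. L\'eautaud, Tunneling estimates and approximate controllability for
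hypoelliptic equations, \emph{Mem. Amer. Math. Soc.} 276 (2022).
\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur,
\emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{Mi} L. Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like
semigroups, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010).
\bibitem{PT} P. Pfeiffer, M. T\"aufer, Magnetic Bernstein inequalities and spectral inequality
on thick sets for the Landau operator, arXiv:2309.14902.
\bibitem{St} D. Stroock, The Kac approach to potential theory I, \emph{J. Math. Mech.} 16
(1967).
\bibitem{Ta} C. Tamekue, Null controllability of the parabolic spherical Grushin equation,
\emph{ESAIM Control Optim. Calc. Var.} 28 (2022), Paper 70.
\end{thebibliography}
\end{document}
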